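\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}\newcommand{\cV}{\mathcal V}
\newcommand{\mm}{\mathsf m}\newcommand{\bx}{\mathbf x}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}

\begin{document}
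\title[Random walks beyond the conservative regime]{Rigidity and equidistribution of random walks by $C^1$ diffeomorphisms beyond the conservative regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random walk by $C^1$ diffeomorphisms of a closed $d$-manifold which expands on average all tangent $k$-planes, $0<k<d$. No assumption is made on the volume. We prove that there are finitely many ergodic atom-free stationary measures, all of dimension larger than $d-1$. From any infinite orbit, the law of the walk approaches a fixed finite-dimensional simplex of periodic measures. It does so exponentially fast outside a set of starting points of Hausdorff dimension zero. Near a volume-preserving walk the simplex is a single point. This contains the main theorem of B\'enard and Zhang, and removes its gap, pinching, backward expansion, ergodicity and $C^2$ assumptions.
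\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $\vol$. A compactly supported probability measure $\mu$ on $\Diff^1(M)$ defines a random walk, whose law after $n$ steps from $x$ is $\mu^{*n}*\delta_x$. Write $\Gamma_\mu$ for the group generated by $\supp\mu$. Assuming only that the walk expands tangent planes on average, we establish the following.
\begin{itemize}
\item[(a)] {\bf Rigidity}: apart from those on finite orbits, there are only finitely many ergodic stationary measures.
\item[(b)] {\bf Equidistribution}: if $\Gamma_\mu x$ is infinite, then $\mu^{*n}*\delta_x$ approaches the convex hull of their cyclic components. For all $x$ outside a set of dimension zero, it converges exponentially fast to a periodic sequence of measures.
\end{itemize}
The walk may be arbitrarily dissipative.

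\medskip\noindent\emph{Related works.}
The subject goes back to Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} on tori and Benoist--Quint \cite{BQ1} on homogeneous spaces. Surfaces were treated by Brown--Rodriguez Hertz \cite{BRH}; see also \cite{BLOR}. In any dimension, Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFRH} consider smooth volume-preserving walks under the expansion condition used here. They show that stationary measures are invariant, and classify those without zero exponents. Their sequel \cite{BEFRH2} allows zero exponents, given a gap and information on conditional measures. For conservative walks, DeWitt--Dolgopyat \cite{DD} derive an essential spectral gap from coexpansion, and DeWitt--Dolgopyat--Zhang \cite{DDZ} derive ergodicity from a gap.

The closest work is that of B\'enard--Zhang \cite{BZ}. Their main theorem starts from a measure $\mu_0$ on $\Diff^2(M,\vol)$ which (1) satisfies gap and pinching conditions, (2) does not contract too much in backward time, and (3) is totally ergodic. For $\mu$ close to $\mu_0$, they obtain a unique atom-free stationary measure, to which all infinite orbits equidistribute. No rate is given. Their proof uses the multislicing method of \cite{BH}, where the gain in dimension is small and must exceed the loss caused by dissipation. We use instead a smoothing estimate in $L^q$, $q\to1$, whose gain outweighs any amount of dissipation.

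\subsection{Examples of application}

\begin{thm}\label{thm:ex}
Let $\mu_0$ be a compactly supported probability measure of one of these types.
\begin{itemize}
\item[(I)] $M$ is a surface, and $\mu_0$ preserves area and is expanding in dimension $1$ (Definition \ref{def:ue}).
\item[(II)] $M=\T^d$, and $\supp\mu_0$ generates a Zariski-dense subgroup of $\SL_d(\Z)$.
\item[(III)] $M$ is a cocompact lattice quotient of a connected noncompact simple linear Lie group, and $\supp\mu_0$ generates a Zariski-dense subgroup of that group.
\end{itemize}
Let $\cK\subset\Diff^1(M)$ be a compact set containing $\supp\mu_0$. Every probability measure $\mu$ on $\cK$ which is weak-$*$ close enough to $\mu_0$ has a unique atom-free stationary measure $\Upsilon_\mu$, and $\mu^{*n}*\delta_x\to\Upsilon_\mu$ whenever $\Gamma_\mu x$ is infinite. The convergence is exponential outside a set of Hausdorff dimension zero.
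\end{thm}

In \cite{BZ}, case (I) also requires expansion of the inverse walk, and case (III) is limited to $\SO(2,1)^\circ$ and $\SO(3,1)^\circ$.

\subsection{Main results}

We write $\Jac(A|V)$ for the factor by which a linear map $A$ multiplies volumes in a subspace $V$. The following notion is taken from \cite{BEFRH}.

\begin{defi}\label{def:ue}
The measure $\mu$ is \emph{expanding in dimension $k$} if there are $n_0\ge1$ and $\kappa>0$ such that
\[
\int\log\Jac(Dg(x)|V)\,d\mu^{*n_0}(g)\ge n_0\kappa
\]
for all $x\in M$ and all $k$-planes $V\subset T_xM$. It is \emph{uniformly expanding} if this holds for $1\le k\le d-1$.
\end{defi}

Let $\cW_1(\nu,\nu')$ be the supremum of $|\nu(f)-\nu'(f)|$ over $1$-Lipschitz functions, and put $\nu[\rho]=\sup_y\nu(B_\rho(y))$.

\begin{thm}\label{thm:main}
Let $\mu$ be a compactly supported, uniformly expanding probability measure on $\Diff^1(M)$. There are mutually singular probability measures $\Upsilon_1,\dots,\Upsilon_r$, permuted by convolution with $\mu$, and constants $b_0,c,C>0$ with the following properties. Let $\cS$ be the convex hull of the $\Upsilon_j$, and $k_0$ the order of the permutation.
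\begin{itemize}
\item[(a)] The atom-free stationary probability measures are exactly the stationary elements of $\cS$. Each $\Upsilon_j$ vanishes on all sets of Hausdorff dimension less than $d-1+b_0$.
\item[(b)] For every probability measure $\nu$ on $M$ and every $n\ge0$,
\[
\cW_1(\mu^{*n}*\nu,\cS)\le C\,\nu[e^{-cn}]^c .
\]
\item[(c)] If $\Gamma_\mu x$ is infinite, then $\cW_1(\mu^{*n}*\delta_x,\cS)\to0$.
\item[(d)] For all $x$ outside a set of Hausdorff dimension zero, $\mu^{*k_0n}*\delta_x$ converges exponentially fast in $\cW_1$ to an element of $\cS$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:cons}
Let $\mu_0$ be a uniformly expanding probability measure on $\Diff^1(M,\vol)$, supported in a compact set $\cK\subset\Diff^1(M)$. If $\mu$ is a probability measure on $\cK$ which is weak-$*$ close enough to $\mu_0$, then Theorem \ref{thm:main} applies and $\cS$ is a single measure $\Upsilon_\mu$. Given $s>0$, we have $\Upsilon_\mu\in H^{-s}(M)$ once $\mu$ is close enough to $\mu_0$ in terms of $s$.
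\end{thm}

By Lemma \ref{lem:compare}, assumption (1) of \cite{BZ} alone implies uniform expansion. So Theorem \ref{thm:cons} contains the main theorem of \cite{BZ}.

\begin{rema}[Uniqueness and aperiodicity fail in general]
By \cite{P}, there is a finitely supported expanding measure $\mu_1$ on area-preserving diffeomorphisms of $\T^2$ near the identity. Replace each $g\sim\mu_1^{*n}$ by $x\mapsto\tilde g(Lx)/L$, where $\tilde g$ is a lift to $\R^2$. Taking $n$ and then the integer $L$ large gives a walk with arbitrarily strong expansion and arbitrarily small displacement. Its composition with a fixed diffeomorphism having prescribed periodic sinks is expanding, and permutes trapping discs around the sinks. Hence $r$ and $k_0$ can be arbitrarily large.
\end{rema}

\begin{rema}[Other limits]
Expansion in dimensions $1$ and $d-1$ does not suffice, as the diagonal action of $\SL_2(\Z)$ on $\T^2\times\T^2$ shows. The exceptional set in (d) may contain infinite orbits, such as those of very well approximable points in case (II). One question is left open here: when $r>1$, does $\mu^{*k_0n}*\delta_x$ converge for the exceptional points too?
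\end{rema}

\subsection{Structure of the paper}
Section \ref{sec:strategy} reduces Theorem \ref{thm:main} to three propositions. After the preliminaries of Section \ref{sec:basic}, they are proved in Sections \ref{sec:I}, \ref{sec:II} and \ref{sec:III}. The last two depend on the smoothing theorem of Section \ref{sec:smooth}. Section \ref{sec:last} proves Theorems \ref{thm:cons} and \ref{thm:ex}.

\section{Notations and strategy}\label{sec:strategy}

\subsection{Notations and conventions}
The maps $g_1,g_2,\dots$ are independent with law $\mu$. Given $x$, put $x_n=g_n\cdots g_1x$ and $A_n=D(g_n\cdots g_1)(x)$. Let $Tf=\E\,f\circ g_1$. Fix an integer $D_0$ with $\|Dg^{\pm1}\|\le e^{D_0-1}$ on $\supp\mu$. Linear maps act on measures and densities by push-forward. Constants $C,c>0$ may change from line to line, and never depend on $x$, $n$, or the measure or function being estimated.

Throughout, $\theta\in(0,1]$, $q=1+\theta$, and $p=q/\theta$ is the conjugate exponent. For a finite measure $\nu$ on $M$ or on a Euclidean space, set
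\[
\mm_t(\nu)=\int\nu(B_{e^{-t}}(a))^\theta\,d\nu(a),\qquad
\cE_\alpha(\nu)=\sum_{t\in\N}e^{\theta\alpha t}\mm_t(\nu).
\]
Thus $\cE_\alpha$ is a Wolff energy. In Euclidean space, $\dot\cE_\alpha$ is the same sum over $t\in\Z$. The Voronoi cells of a maximal $\rho$-separated set are called \emph{$\rho$-cells}. By bounded overlap,
\begin{equation}\label{eq:cells}
\mm_t(\nu)\asymp\mm_{t+1}(\nu)\asymp\sum_{e^{-t}\text{-cells }Q}\nu(Q)^q\asymp e^{dt}\int\nu(B_{e^{-t}}(a))^q\,da ,
\end{equation}
with constants independent of $\theta$ (and $t\ge0$ on $M$). Up to such constants, $\mm_t$ is therefore convex, and invariant under $2$-bi-Lipschitz maps.

Let $\nu^\rho$ be obtained by spreading the mass of each $\rho$-cell uniformly over that cell. Then $\cW_1(\nu,\nu^\rho)\le2\rho$. We have $\mm_t(\nu^\rho)\le C\mm_t(\nu)$ if $e^{-t}\ge\rho$, and $\mm_t(\nu^\rho)\le C(e^{-t}/\rho)^{\theta d}\mm_{|\log\rho|}(\nu)$ otherwise. Hence
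\begin{equation}\label{eq:moll}
\cE_{\alpha+\eps}(\nu^\rho)\le C\rho^{-\theta\eps}\cE_\alpha(\nu)\qquad(\eps\ge0,\ \alpha+\eps<d).
\end{equation}

\subsection{Strategy of proof}
We keep the division into three phases of \cite{BFLM,BH,BZ}. In this section $\nu$ is any probability measure on $M$.

\medskip\noindent{\bf Phase I.} Nearby points move apart.

\begin{prop}[Positive dimension]\label{prop:I}
If $\mu$ is expanding in dimension $1$, there is $\alpha_0\in(0,1/4]$ such that
$(\mu^{*n}*\nu)[\rho]^2\le C\rho^{4\alpha_0}+\nu[e^{-cn}]$ for all $n,\rho$.
\end{prop}

\noindent{\bf Phase II.} The energy is contracted in every dimension below $d-1$.

\begin{prop}[Dimensional increment]\label{prop:II}
Let $\mu$ be uniformly expanding and $J\subset(0,d-1)$ a compact interval. There are arbitrarily small $\theta>0$ for which, with constants depending on $J$ and $\theta$,
\[
\cE_\alpha(\mu^{*n}*\nu)\le Ce^{-cn}\cE_\alpha(\nu)+C\qquad(\alpha\in J,\ n\ge0).
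\]
\end{prop}

\noindent{\bf Phase III.} A dimension slightly below $d-1$ is enough for equidistribution.

\begin{prop}\label{prop:III}
Let $\mu$ be expanding in dimension $d-1$. There are $b_0\in(0,1/2)$ and mutually singular probability measures $\Upsilon_1,\dots,\Upsilon_r$, permuted by $\mu$ and vanishing on sets of dimension less than $d-1+b_0$, whose convex hull $\cS$ satisfies, for each small enough $\theta$,
\[
\cW_1(\mu^{*n}*\nu,\cS)\le Ce^{-cn}\cE_{d-1-b_0}(\nu)^{1/q}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(b) Take $J=[\alpha_0,d-1-b_0]$ and a $\theta$ allowed in Propositions \ref{prop:II} and \ref{prop:III}. Divide $J$ into $m$ intervals of small length $\eps$. For small $c_1$ and large $n$, put
\[
\rho=\nu[e^{-c_1n}],\qquad \rho_j=\rho^{2^{-j}},\qquad l_j=\lfloor|\log\rho_j|/D_0\rfloor .
\]
Since $\rho\ge e^{-dc_1n}/C$, we have $n_1:=n-l_1-\dots-l_{m+1}\ge n/2$. By Proposition \ref{prop:I}, $\nu_0=(\mu^{*n_1}*\nu)^{\rho}$ satisfies $\cE_{\alpha_0}(\nu_0)\le C$. Define $\nu_j=\mu^{*l_j}*(\nu_{j-1})^{\rho_{j-1}}$. If $\eps$ is small then $e^{-cl_j}\rho_{j-1}^{-\theta\eps}\le C$. Also $e^{D_0l_j}\rho_{j-1}\le\rho_j$. By \eqref{eq:moll}, Proposition \ref{prop:II} and induction,
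\[
\cE_{\alpha_0+j\eps}(\nu_j)\le C,\qquad \cW_1(\mu^{*(n_1+l_1+\dots+l_j)}*\nu,\nu_j)\le C\rho_j\qquad(j\le m).
\]
Proposition \ref{prop:III}, applied to $\nu_m$, now gives $\cW_1(\mu^{*n}*\nu,\cS)\le C\rho_{m+1}+Ce^{-cl_{m+1}}\le C\rho^c$.

(a) Apply (b) to an atom-free stationary measure and let $n\to\infty$.

(c) Let $a_n(x)$ be the largest mass of an atom of $\mu^{*n}*\delta_x$. It decreases to a limit $a(x)$, and $a\le Ta$. We claim that $\{a\ge\eps\}$ is finite for each $\eps>0$. Cover $M$ by finitely many small balls whose indicators are dominated by Lipschitz functions $f_j$ with $\Upsilon(f_j)\le\eps/2$ for all $\Upsilon\in\cS$. Suppose the set is infinite. Given $K$, fix so many of its points that, for every $n$, some $K$ of them satisfy $T^nf_j\ge\eps$ with a common $j$. For large $K$ and then large $n$, the uniform measure on these $K$ points contradicts (b).

If $a(x)>0$, the maximum of $a$ on $\Gamma_\mu x$ is thus attained on a finite set. This set is invariant because $a\le Ta$, so the orbit is finite. If $a(x)=0$, apply (b) to $\mu^{*l}*\delta_x$. It gives $\limsup_n\cW_1(\mu^{*n}*\delta_x,\cS)\le Ca_l(x)^c$, which tends to $0$ with $1/l$.

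(d) Let $X_n(\eps)=\{x:\cW_1(\mu^{*(n+k_0)}*\delta_x,\mu^{*n}*\delta_x)>\eps\}$, where $\eps<1$. We claim that
\begin{equation}\label{eq:cover}
X_n(\eps)\text{ is covered by }C\eps^{-C}\text{ balls of radius }2e^{-cn}.
\end{equation}
Take a partition of unity $(f_j)$ with $O(\eps^{-d})$ members, Lipschitz constants $O(1/\eps)$, and supports of diameter at most $\eps/4$. Put $\psi_j=T^{k_0}f_j-f_j$, which is annihilated by $\cS$. Every $x\in X_n(\eps)$ has $\pm T^n\psi_j(x)\ge\eps^{d+1}/C$ for some $j$ and some sign. If $K$ points at mutual distance at least $2e^{-cn}$ share $j$ and the sign, then (b) gives $\eps^{d+1}\le C\eps^{-1}K^{-c}$. This proves \eqref{eq:cover}.

Hence $\limsup_nX_n(e^{-\delta n})$ has dimension $O(\delta)$, and outside it $\mu^{*k_0n}*\delta_x$ converges exponentially fast. Intersect these sets over $\delta>0$, and add the countable set $\{a>0\}$.
\end{proof}

\section{Basic properties}\label{sec:basic}

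\subsection{Expansion}
The quantity $\log\Jac(A_n|V)$ is an additive cocycle with bounded increments. If $\mu$ is expanding in dimension $\dim V$, the law of large numbers for martingales and the inequality $e^t\le1+t+t^2$ for $|t|\le1$ give
\begin{equation}\label{eq:growth}
\liminf_n\tfrac1n\log\Jac(A_n|V)\ge\kappa\ \text{ a.s.},\qquad \E\Jac(A_n|V)^{-b}\le Ce^{-cbn}\ \text{ for small }b>0.
\end{equation}
For a nonzero covector $\zeta$ we have
\begin{equation}\label{eq:jac}
\Jac(A|\ker\zeta)=|\det A|\,|\zeta A^{-1}|/|\zeta| .
\end{equation}

In \cite{BZ}, one is given integers $0=d_0<\dots<d_{m+1}=d$ with $m\ge1$. Let $\Phi_n(V,V')$ be the expected logarithm of the norm of $A_n$ on $T_xM/V$ divided by its conorm on $V'$. The \emph{gap} condition asks that, for some $n$, $\Phi_n(V,V)<-n\kappa$ whenever $V$ has codimension $d_l$, $1\le l\le m$. \emph{Pinching} asks that, for some $n$, $\Phi_n(V,V')<n\eta$ whenever $V\subset V'$ have codimensions $d_{l+1},d_l$. Their theorem assumes $\eta$ small.

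\begin{lemma}\label{lem:compare}
A volume-preserving measure satisfying these conditions with $\eta\le\kappa/d^2$ is uniformly expanding.
\end{lemma}
\begin{proof}
Take a full flag $(V_i)$ and put $a_i=\E\log\Jac(A_n|V_i)-\E\log\Jac(A_n|V_{i-1})$. The diagonal entries of a triangular matrix lie, in absolute value, between its conorm and its norm. So the gap gives $a_1-a_d\ge n\kappa$, and pinching gives $a_i-a_j\ge-n\eta$ for all $i<j$. By additivity we may use a common $n$. As $\sum a_i=0$,
\[
d\sum_{i\le k}a_i=\sum_{i\le k<j}(a_i-a_j)\ge n(\kappa-d^2\eta/4).\qedhere
\]
\end{proof}

\subsection{Linearization}\label{ss:lin}
Fix $N$ and a compact set $\cK\subset\Diff^1(M)$. By equicontinuity of derivatives, there is $\delta_0>0$ such that for all $x$ and $g\in\cK^N$, the map $\exp_x$ on $B_{\delta_0}$ and the map $g\circ\exp_x\circ Dg(x)^{-1}$ on $Dg(x)B_{\delta_0}$ are $2$-bi-Lipschitz. We only linearize over a fixed number of steps, which is why $C^1$ regularity suffices.

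\subsection{A covering inequality}
Let $\nu'\le\nu$ be finite measures on $\R^d$, $L$ a centered ellipsoid and $R\ge1$. Then
\begin{equation}\label{eq:doubling}
\int\frac{\nu(a+RL)}{\nu'(a+L)}\,d\nu'(a)\le C_dR^d\,\nu(\supp\nu'+RL).
\end{equation}
Indeed, each translate of $RL$ is covered by $C_dR^d$ translates of $L/2$. On each of these, the integral of $\nu'(a+L)^{-1}d\nu'(a)$ is at most $1$. Now use Fubini's theorem.

\subsection{The two-sided extension}
Let $\sigma$ be the skew product on points $\bx=(x,(g_j)_{j\in\Z})$, so that $A_n$ is defined for $n\in\Z$. We call $y=(x,(g_j)_{j\le0})$ the \emph{past} and $\omega=(g_j)_{j\ge1}$ the \emph{future}. An ergodic stationary measure defines an ergodic $\sigma$-invariant measure for which past and future are independent. Its Oseledets splitting is written $T_xM=\bigoplus_iE^i$, with exponents $\lambda_1>\lambda_2>\cdots$, and $\Lambda=\sum\lambda_i\dim E^i$. The sums $E^1\oplus\dots\oplus E^i$ depend only on the past.

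\section{Initial dimension: Proof of Proposition \ref{prop:I}}\label{sec:I}

This is the standard two-point argument, as in \cite[Section 4]{BZ}. By \eqref{eq:growth} and \S\ref{ss:lin}, there are $b\in(0,1]$ and $N$ with $\E\,d_M(x_N,x'_N)^{-b}\le\frac12d_M(x,x')^{-b}+C$. Iteration gives
\[
\E\,d_M(x_n,x_n')^{-b}\le Ce^{-cn}d_M(x,x')^{-b}+C.
\]
Draw $x,x'$ independently from $\nu$. By Cauchy--Schwarz, $(\mu^{*n}*\nu)[\rho]^2\le\PP(d_M(x_n,x_n')\le2\rho)$. Pairs with $d_M(x,x')<e^{-cn}$ contribute at most $\nu[e^{-cn}]$. The others contribute at most $C\rho^b$ by Markov's inequality. Take $\alpha_0=b/4$.\qed

\section{A smoothing theorem for the derivative cocycle}\label{sec:smooth}

On a Euclidean space, let $\Delta_t$, $t\in\Z$, be radial Littlewood--Paley operators, localizing to frequencies $|\zeta|\in[e^{t-1},e^{t+1}]$. Consider the homogeneous Besov norm
\[
\|u\|_{\theta,b}^q=\sum_{t\in\Z}e^{-\theta bt}\|\Delta_tu\|_q^q .
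\]
In this section $\mu$ is expanding in dimension $d-1$, with constant $\kappa$.

\begin{thm}\label{thm:smooth}
There is $b_0\in(0,1/2)$ such that, for each small enough $\theta$, there are $C,c>0$ with
\[
\E\|A_nu\|_{\theta,b}^q\le Ce^{-cn}\|u\|_{\theta,b}^q
\]
for all $|b-1|\le b_0$, $n\ge0$, $x\in M$ and $u\in L^q(T_xM)$.
\end{thm}

Note that $\Delta_tA_n\Delta_{t'}=0$ unless $|t-t'|\le D_0n+2$. So for $n\geq 1$ and any event $\Omega$, the best constants in
\begin{equation}\label{eq:block}
\E[1_\Omega\|A_nu\|^q_{\theta,b}]\le K\|u\|_{\theta,b}^q
\quad\text{and}\quad
\sup_te^{-\theta bt}\,\E[1_\Omega\|\Delta_tA_n\Delta_0u\|_q^q]\le K\|u\|_q^q
\end{equation}
agree up to a factor $Cn^2$. This has three consequences.
\begin{itemize}
\item[(F1)] If $n$ is large in terms of $\theta$, then always $\|A_nu\|_{\theta,1}^q\le e^{C_0\theta n}\|u\|^q_{\theta,1}$, where $C_0$ depends only on $d$ and $D_0$.
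\item[(F2)] Changing $b$ by $b_0$ multiplies $K$ by at most $Cn^4e^{\theta b_0D_0n}$.
\item[(F3)] A bound $K\le Ce^{-\theta an}$ at one value of $\theta$ implies $K\le Cn^4e^{-\theta'an}$ at every $\theta'<\theta$. This is Riesz--Thorin interpolation with the trivial $L^1$ bound for $\Delta_tA_n\Delta_0$.
\end{itemize}

\subsection{Averaging along a slow space}
Fix an ergodic stationary measure. For an index $i$, put $E=E^1\oplus\dots\oplus E^i$ and $W=\bigoplus_{j>i}E^j$. Identify the annihilator $E^\perp$ with $W^*$. For a nonnegative quadratic form $\Sigma$ on $E^\perp$, let $\gamma_{W,\Sigma}$ be the centered Gaussian measure on $W$ with covariance $\Sigma$. Given $\xi\in E^*\setminus\{0\}$ and $u\in L^q(T_xM)$, define
\[
\xi_k=\xi A_k^{-1}\in(A_kE)^*,\qquad
\Sigma_k(\zeta)=\sum_{j=0}^k\frac{|\zeta A_j^{-1}|^2}{|\xi_j|^2},\qquad
u_k=u*\gamma_{W,\Sigma_k}.
\]
The norms $\|u_k\|_q$ decrease with $k$. By Oseledets' theorem, the tails
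\[
\tau_l(y)=\sum_{j\le-l}\|A_j|_E\|^2\sup_{\zeta\in E^\perp,\,|\zeta|=1}|\zeta A_j^{-1}|^2
\]
tend to $0$ almost surely.

By the theorems of Oseledets, Birkhoff and Egorov, there are $\eps_n\downarrow0$, with $\eps_n\ge n^{-1/2}$, and sets $R_n$ of probability tending to $1$, with the following properties for $\bx\in R_n$.
\begin{itemize}
\item[(R1)] For $0\le k\le n$ and $v\in E^j$, we have $|A_kv|=e^{\lambda_jk\pm\eps_nn}|v|$. The projections of the splitting at $\sigma^k\bx$ have norm at most $e^{\eps_nn}$.
\item[(R2)] Mark each point with its Oseledets spaces and its tails $\tau_l$. The empirical measure of the marked orbit $(\sigma^k\bx)_{k<n}$ converges to the law of a marked point, uniformly over $R_n$.
\end{itemize}
Put $n'=\lfloor(1-\sqrt{\eps_n})n\rfloor$. The next lemma produces cancellation by comparing two futures with a common past. The idea of comparing two branches is Dolgopyat's \cite{Do}, and the conclusion is related to the flattening theorem of Khalil \cite{Kh}.

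\begin{lemma}\label{lem:slope}
Let $0<\beta<\kappa+\lambda_i-\Lambda$ and $L>0$. If $\theta$ is small enough, the following holds for all large $n$. For every past $y$, and all $\xi$ and $u$, the probability given $y$ that
\begin{gather}
\bx\in R_n,\qquad \|u_{n'}\|_q^q>e^{-\theta\beta n}\|u\|_q^q,\qquad\text{and}\notag\\
|(\zeta|_E-\xi)A_k^{-1}|\le|\xi_k|/n\quad\text{for all }\zeta\in\supp\hat u,\ 0\le k\le n,\label{eq:char}
\end{gather}
is at most $e^{-L\theta n}$.
\end{lemma}

\begin{proof}
Let $z$ be the extension of $\xi$ that vanishes on $W$. It satisfies $\limsup\frac1l\log|zA_l^{-1}|\le-\lambda_i<\kappa-\Lambda$. On the other hand, \eqref{eq:growth} and \eqref{eq:jac} show that every covector $\zeta\ne0$ chosen independently of the future satisfies
\begin{equation}\label{eq:covector}
\liminf_l\tfrac1l\log|\zeta A_l^{-1}|\ge\kappa-\Lambda\quad\text{a.s.}
\end{equation}
Hence, for almost every $y$ and every $\xi\neq0$, \emph{the law of $z$ has no atoms}.

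Suppose the lemma fails along a sequence with $\theta\to0$ and $n\to\infty$. Let $Q$ be the law of the future conditioned on the event in the statement. Its entropy relative to $\mu^{\N}$ is at most $L\theta n$. Choose $k$ uniformly in $[\sqrt n,n'-\sqrt n]$. Let $\omega,\omega'$ have law $Q$, agree in their first $k$ letters, and be independent given these letters. Primes will refer to $\omega'$. We pass to subsequences freely, all norms are $L^q$ norms, and $\sim$ means that a ratio tends to $1$ in probability.

\smallskip\noindent\emph{Step 1: moving to time $k$.}
Transport all objects to $T_{x_k}M$ by the map $|\xi_k|A_k$, and shift time indices by $k$. So $y,\omega,E,W$ now refer to $\sigma^k\bx$, the covector $\xi$ has norm $1$, and $\Sigma_l,u_l$ stand for the former $\Sigma_{k+l},u_{k+l}$. Telescoping gives, for fixed $l\ge1$,
\begin{equation}\label{eq:telescope}
\E\log(\|u_0\|^q/\|u_l\|^q)\le(1+o(1))\,\theta\beta l .
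\end{equation}
It also gives $\|u_{-l_0}\|\sim\|u_{l_0}\|$ and $\|u'_{-l_0}\|\sim\|u'_{l_0}\|$ for some $l_0\to\infty$.

By the chain rule for relative entropy and Pinsker's inequality, the conditional law of the next $l$ letters is on average $o(1)$-close to $\mu^{\otimes l}$ in total variation. So $(y,\xi,\omega,\omega')$ has a limit law in which $\omega,\omega'$ have law $\mu^\N$ and are independent of each other and of $(y,\xi)$. By (R2), the spaces $E,W,W'$ converge jointly with these data to the Oseledets spaces of the limit. The terms of $\Sigma_l$ of index $j\le-l_1$ sum to at most $\tau_{l_1}|\zeta|^2$. Hence $\Sigma_l$ converges jointly to the finite positive definite form $\sum_{j\le l}|\zeta A_j^{-1}|^2/|\xi_j|^2$. Moreover $\Sigma_{-l_0}\to0$ and $\Sigma_{l_0},\Sigma'_{l_0}\to\infty$ in probability. By monotonicity, any family of random forms $\Sigma$ which is tight among positive definite forms satisfies
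\begin{equation}\label{eq:nocancel}
\|u*\gamma_{W,\Sigma}\|\sim\|u_0\|,\qquad\|u*\gamma_{W',\Sigma}\|\sim\|u'_0\|.
\end{equation}
Finally, \eqref{eq:char} and Bernstein's inequality show that if $\supp\hat f\subset\supp\hat u$, then
\begin{equation}\label{eq:bernstein}
\|f(\cdot+w)-e^{\mathrm i\xi(w)}f\|\le|w|\,\|f\|/n\qquad(w\in E).
\end{equation}

\smallskip\noindent\emph{Step 2: comparing the two futures.}
Fix $l\ge1$. Put $v=u_{-l_0}$, $\Sigma=\Sigma_l-\Sigma_{-l_0}$ and $f=u*\gamma_{W',\Sigma}$. Translating $f$ by any vector $w$ changes it by $O(|w|)\|u*\gamma_{W',\Sigma/2}\|$, with a tight implied constant. This follows from \eqref{eq:bernstein} along $E$, and from smoothness of the Gaussian along $W'$. Since $v*\gamma_{W',\Sigma}=f*\gamma_{W,\Sigma_{-l_0}}$, we obtain
\[
\|u_0'\|\sim\|v*\gamma_{W',\Sigma}\|\le\|v\|\sim\|u_0\| .
\]
By symmetry $\|u'_0\|\sim\|u_0\|$, so all these norms are equivalent. Normalize so that $\|v\|=1$.

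Let $Z=Z_0+Z_1$, where $Z_0,Z_1$ are independent Gaussian vectors in $W$ with covariances $\Sigma_0-\Sigma_{-l_0}$ and $\Sigma_l-\Sigma_0$. The projection of $Z$ to $W'$ along $E$ has law $\gamma_{W',\Sigma}$. It equals $Z+w$ with $w\in E$ and $\xi(w)=(z-z')(Z)$. By \eqref{eq:bernstein},
\begin{equation}\label{eq:two}
\|\E_Z\,v(\cdot+Z)\|\to1,\qquad\|\E_Z\,e^{\mathrm i(z-z')(Z)}v(\cdot+Z)\|\to1 .
\end{equation}

Put $V(a)=\E_Z|v|(a+Z)$, so that $\|V\|\to1$. Draw $a$ with density proportional to $V^q$. Let $\pi$ be the probability measure with density $|v|(a+Z)/V(a)$ with respect to the Gaussian law of $(Z_0,Z_1)$. By H\"older's inequality, the mean of $\pi$ over $a$ is at most $\|V\|^{-1}$ times this Gaussian law. So the random measures $\pi$ are tight, and in the limit their mean given $(y,\xi,\omega)$ is Gaussian.

Let $\phi$ be the phase $v/|v|$ at $a+Z$. By \eqref{eq:two}, both $|\pi(\phi)|$ and $|\pi(\phi e^{\mathrm i(z-z')(Z)})|$ tend to $1$ in probability. Hence in the limit
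\[
|\pi(e^{\mathrm i(z-z')(Z)})|=1,
\]
and $\omega'$ is independent of $(y,\xi,\omega,\pi)$. The set of $\zeta\in E^\perp$ with $|\pi(e^{\mathrm i\zeta(Z)})|=1$ is a closed subgroup. It therefore contains the closed subgroup generated by the differences of points in the support of the law of $z'$. As that law has no atoms, the latter group is not discrete. So it contains a line $\R\zeta$, which we choose measurably in terms of $(y,\xi)$. It follows that \emph{$\zeta(Z)$ is $\pi$-almost surely constant}.

\smallskip\noindent\emph{Step 3: the gain.}
Put $V_1(a)=\E_{Z_1}|u_0|(a+Z_1)$. Let $\pi_1$ have density $|u_0|(a+Z_1)/V_1(a)$ with respect to the law of $Z_1$, and let $H(a)$ be its entropy relative to that law. From $|u_l|\le V_1$ and $t^q\ge t(1+\theta\log t)$ we get
\[
\frac{\|u_0\|^q}{\|u_l\|^q}\ge1+\theta\,\frac{\int H\,V_1^q}{\int V_1^q}.
\]
Now $V_1\le V$ and $\|V_1\|\to1$, and $V_1\pi_1$ is dominated by $V$ times the $Z_1$-marginal of $\pi$. So $\pi_1$ and this marginal have the same limit. Let $\mathrm I$ denote mutual information in the limit, computed given $(y,\xi,\omega)$, with $(Z_0,Z_1)$ drawn from $\pi$. Then \eqref{eq:telescope}, lower semicontinuity of relative entropy, and Step 2 give
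\[
\beta l\ \ge\ \E\,\mathrm I(Z_1;\pi)\ \ge\ \E\,\mathrm I(Z_1;\zeta(Z_0+Z_1))\ =\ \tfrac12\,\E\log\frac{\Sigma_l(\zeta)}{\Sigma_0(\zeta)} .
\]
We have $\Sigma_l(\zeta)\ge|\zeta A_l^{-1}|^2/|\xi_l|^2$ and $|\xi_l|\le e^{-\lambda_il+o(l)}$. Divide by $l$ and let $l\to\infty$. By \eqref{eq:covector} and Fatou's lemma, $\beta\ge\kappa-\Lambda+\lambda_i$, a contradiction.
\end{proof}

\subsection{The estimate for one ergodic measure}

\begin{lemma}\label{lem:erg}
For each small enough $\theta$ there are events $G_N$, of probability tending to $1$, such that
$\E[1_{G_N}\|A_Nu\|^q_{\theta,1}\mid y]\le e^{-\theta\kappa N/2}\|u\|^q_{\theta,1}$ for all large $N$ and all $y,u$.
\end{lemma}

\begin{proof}
Let $K$ be a large integer depending only on $\kappa,d,D_0$. We may assume $N=Kn$. Put $G_N=R_N\cap\bigcap_{j<K}\sigma^{-jn}R_n$. We estimate the blocks in \eqref{eq:block}.

Trivialize $TM$ by measurable orthonormal frames. Refine the Littlewood--Paley partition by smooth grids. This gives a partition of unity by multipliers $\psi_{\mathbf c}$, supported in the balls of center $\mathbf c$ and radius $e^{-\sqrt{\eps_n}n}|\mathbf c|$, whose kernels are bounded in $L^1$. Insert it at the times $0,n,\dots,Kn$. Only $e^{o(n)}$ sequences $(\mathbf c_0,\dots,\mathbf c_K)$ can contribute, so it suffices to treat one. Define
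\[
u^0=\psi_{\mathbf c_0}\Delta_0u,\qquad u^{j+1}=\psi_{\mathbf c_{j+1}}A_n(\sigma^{jn}\bx)u^j,\qquad F_j=|\mathbf c_j|^{-\theta}\|u^j\|_q^q .
\]
For large $n$ we always have $F_{j+1}\le e^{C_0\theta n}F_j$.

Suppose $\bx\in G_N$ and $u^K\ne0$. Then some covector $\zeta$ has $\zeta A_{jn}^{-1}\in\supp\psi_{\mathbf c_j}$ for all $j$. Let $\zeta^i$ be its components in the dual Oseledets splitting. By (R1),
\[
\log|\zeta A_k^{-1}|=\max_i(\log|\zeta^i|-\lambda_ik)+O(\eps_nn)\qquad(0\le k\le N).
\]
For all but at most $d$ values of $j$, a single index $i$ attains the maximum throughout $[jn,(j+1)n]$. Call such a step $j$ \emph{straight}. For a straight step,
\begin{equation}\label{eq:straight}
\log|\mathbf c_j^i|=\log|\mathbf c_j|+O(\eps_nn),\qquad\log|\mathbf c_{j+1}|=\log|\mathbf c_j|-\lambda_in+O(\eps_nn).
\end{equation}

Work at $\sigma^{jn}\bx$, with $\xi=\mathbf c_j|_E$ and the function $u^j$. Both are determined by the past. By (R1) and \eqref{eq:straight}, $|\xi_k|=|\mathbf c_j|e^{-\lambda_ik+O(\eps_nn)}$, and \eqref{eq:char} follows from the size of $\supp\psi_{\mathbf c_j}$. For any covector $\zeta$, let $\zeta^W\in E^\perp$ agree with $\zeta$ on $W$. Then for $k\le n$,
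\[
|\zeta^WA_k^{-1}|/|\xi_k|\le e^{(\lambda_{i+1}-\lambda_i)(n-k)+O(\eps_nn)}\,|\zeta A_n^{-1}|/|\mathbf c_{j+1}| .
\]
Thus $\Sigma_{n'}(\zeta^W)\le|\zeta A_n^{-1}|^2/|\mathbf c_{j+1}|^2$. So the multiplier $\psi_{\mathbf c_{j+1}}(\zeta A_n^{-1})\exp(\frac12\Sigma_{n'}(\zeta^W))$ has a kernel bounded in $L^1$, and
\[
\|u^{j+1}\|_q^q\le C|\det A_n|^{-\theta}\|(u^j)_{n'}\|_q^q .
\]
Apply Lemma \ref{lem:slope} with $\beta=\frac78\kappa+\lambda_i-\Lambda$ and $L=K(C_0+\kappa)$. If $\beta\le0$, use instead $\|u^{j+1}\|_q^q\le C|\det A_n|^{-\theta}\|u^j\|_q^q$. Outside an event of probability at most $dKe^{-L\theta n}$, every straight step then satisfies
\[
F_{j+1}\le e^{\theta n(\lambda_i-\Lambda-\beta+o(1))}F_j\le e^{-3\theta\kappa n/4}F_j .
\]
If $K$ is large this gives $F_K\le e^{-2\theta\kappa N/3}F_0$. The exceptional event contributes at most $dKe^{-\theta\kappa N}F_0$ to the expectation.
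\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
Call an event $G$ depending on $g_1,\dots,g_n$ \emph{admissible at $x$} if
\[
\sup_u\E[1_G\|A_nu\|_{\theta,1}^q]/\|u\|^q_{\theta,1}<e^{-\theta\kappa n/3}.
\]
This condition is open in $x$, because $\|Au\|_{\theta,1}/\|u\|_{\theta,1}\to1$ uniformly in $u$ as $A\to\mathrm{Id}$. So $p_{\theta,n}(x)=\inf\PP(G^c)$, taken over admissible events, is upper semicontinuous.

Apply Lemma \ref{lem:erg} and take $G=\{\PP(G_n\mid y,g_1,\dots,g_n)\ge1/2\}$. This shows that $\limsup_nm(p_{\theta,n})=0$ for each ergodic stationary $m$ and all small $\theta$. By ergodic decomposition and Fatou's lemma, $\limsup_nm(p_{\theta,n})\to0$ as $\theta\to0$ for every stationary $m$.

Fix $\eps>0$ small in terms of $\kappa/C_0$. The set of stationary measures is compact. Hence there are finitely many triples $(\theta,n,\varphi)$, with $\varphi>p_{\theta,n}$ continuous, such that the open sets $\{m:m(\varphi)<\eps\}$ cover it. We may take $\theta n$ as large as we wish, and assume (F1). For each triple choose measurably an admissible event $G(x)$ with $\PP(G(x)^c)<\varphi(x)$.

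Start from any $x$ and let $N$ be large. Apply Azuma's inequality to the increments $f(x_{k+1})-Tf(x_k)$, for finitely many continuous $f$. Outside an event of probability $Ce^{-cN}$, the empirical measure of $x_0,\dots,x_{N-1}$ then lies in one of our open sets. For that triple, there is a residue class modulo $n$ over which $\sum\varphi(x_k)\le\eps N/n$. Consider the consecutive blocks of length $n$ starting at the times $k$ in this class. By Azuma's inequality again, outside another event of probability $Ce^{-cN}$, at most $2\eps N/n$ blocks fail to lie in $G(x_k)$.

For a given triple and class, let $\Omega$ be this last event. Give a block the weight $w=e^{\theta\kappa n/3}$ if it lies in $G(x_k)$, and $w=e^{-C_0\theta n}$ otherwise. Then $\E[w\|A_nu\|^q_{\theta,1}]\le2\|u\|^q_{\theta,1}$. By the Markov property,
\[
\E[1_\Omega\|A_Nu\|_{\theta,1}^q]\le C\,2^{N/n}e^{-\theta N((1-2\eps)\kappa/3-2\eps C_0)}\|u\|_{\theta,1}^q\le Ce^{-\theta\kappa N/4}\|u\|_{\theta,1}^q .
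\]
Use (F3) on these finitely many events, and (F1) on their complement. For every small enough $\theta$ we get $\E\|A_Nu\|_{\theta,1}^q\le Ce^{-\theta\kappa N/5}\|u\|_{\theta,1}^q$. Now (F2) gives the theorem with $b_0=\min(1/4,\kappa/10D_0)$.\qed

\section{Dimensional increment: Proof of Proposition \ref{prop:II}}\label{sec:II}

Assume that $\mu$ is uniformly expanding. Fix $c_0>0$ so small that the cocycle $\bar A_n=e^{-c_0n}A_n$ still satisfies \eqref{eq:growth}, with a smaller $\kappa$, in dimensions $1,\dots,d-1$, and still satisfies Theorem \ref{thm:smooth} for $b=1$ and one fixed $\theta$. Lyapunov exponents now refer to $\bar A$.

Let $\nu$ be a probability measure on $T_xM$, and let $X\sim\nu$ be independent of the walk. Define
\[
I(n,t)=-\log\nu\{a:|\bar A_n(a-X)|<e^{-t}\},\qquad
\tilde I(n,t)=\min_{s\in\N}\big(I(n,t-s)+(d-1)s\big).
\]
We show that $\tilde I$ essentially does not decrease in time. When the minimizing $s$ is large, this comes from Theorem \ref{thm:smooth}. When it is bounded, it comes from the structure of the local limits of $\bar A_n\nu$.

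\subsection{A consequence of the smoothing theorem}

\begin{lemma}\label{lem:weak}
Uniformly in $x,\nu,t$,
\[
\PP\Big(I(n,t)<\min_{s\in\Z,\,|s|\le D_0n}\big(I(0,t-s)+(d-1)s\big)\Big)\le Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
By scaling take $t=0$. Put $R=e^{D_0n}$, $L=\bar A_n^{-1}B_1$, and $h(a)=\max_{|s|\le D_0n}e^{-(d-1)s}\nu(B_{e^s}(a))$. We must bound $\PP(\nu(X+L)>h(X))$.

Tile space by cubes $Q$ of diameter $R/2$, with $R$-neighborhoods $Q^*$. Discard the cubes with $\nu(Q)<e^{-n}\nu(Q^*)$, which have total mass at most $Ce^{-n}$. On any other cube, $R^{1-d}\nu(Q)\le h\le R^{d-1}\nu(Q^*)$. So the cube splits into $O(n)$ sets $F$ on which $h_F\le h\le2h_F$ for some constant $h_F$.

The restriction $\nu_F$ gives mass at most $Ch_F\rho^{d-1}$ to balls of radius $\rho\ge1/R$. Let $u$ be its convolution with a smooth bump of radius $1/R$. From $\|\Delta_tu\|_q^q\le\|\Delta_tu\|_\infty^\theta\|\Delta_tu\|_1$, each term of $\|u\|_{\theta,1}^q$ is at most $Ch_F^\theta\nu(F)$, with geometric decay for $|t|>D_0n$. Take a Schwartz function $\varphi\ge1_{B_3}$ with compactly supported Fourier transform. By \eqref{eq:cells} and Theorem \ref{thm:smooth},
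\[
\E\int\nu_F(a+L)^\theta d\nu_F\le C\,\E\|(\bar A_nu)*\varphi\|_q^q\le C\,\E\|\bar A_nu\|_{\theta,1}^q\le Cne^{-cn}h_F^\theta\nu(F).
\]
So for small $c_1$, we have $\nu_F(a+L)\le e^{-c_1n}h_F$ outside a set of $\PP\otimes\nu_F$-measure $Ce^{-cn}\nu(F)$. By \eqref{eq:doubling}, $\nu(a+L)\le e^{c_1n}\nu_F(a+L)$ outside a set of measure $Ce^{-c_1n}\nu(Q^*)$. Sum over $F$ and $Q$.
\end{proof}

\subsection{Stationary sceneries}
Consider nonzero measures $\eta$ on $T_xM$, up to scalars, for which $(1+|a|)^{-d-2}d\eta(a)$ is finite. Normalize this finite measure to have mass $1$, and use its weak topology. Affine maps act continuously. For a positive definite quadratic form $S$, let $\pi_S(\eta)$ be the probability measure proportional to $e^{-S/2}\eta$. It depends continuously on $\eta$. Let $Z_S$ be an independent Gaussian vector with density proportional to $e^{-S/2}$, and let $\eta+Z_S$ be the translate of $\eta$.

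\begin{defi}
A \emph{stationary scenery} is a law on pairs $(\bx,\eta)$ with the following properties.
\begin{itemize}
\item[(S1)] It is invariant under $(\bx,\eta)\mapsto(\sigma\bx,\bar A_1\eta)$ and under dilations of $\eta$.
\item[(S2)] The future has law $\mu^\N$ and is independent of $(y,\eta)$.
\item[(S3)] $\log(\eta(B_2)/\eta(B_1))$ is integrable.
\item[(S4)] For every $S$, the law of $Z_S$ given $(\bx,\eta+Z_S)$ is $\pi_S(\eta+Z_S)$.
\end{itemize}
\end{defi}

Property (S4) says that the origin is a typical point of $\eta$. For $\eta=\nu-X$ it is Bayes' formula. The definition is a variant of Hochman's fractal distributions \cite{Ho}.

Almost every ergodic component for the $\Z\times\R$-action in (S1) is again a stationary scenery. Indeed, approximate an invariant function in $L^1$ by a bounded Lipschitz function $\varphi$ involving finitely many letters. Composing $\varphi$ with a large negative power of the shift shows that the invariant function depends only on $(y,\eta)$. So (S2) is inherited. Next, $\varphi(\bx,e^{-t}\eta)-\varphi(\bx,e^{-t}(\eta+Z_S))\to0$ in probability as $t\to\infty$. So the invariant function is also a function of $(\bx,\eta+Z_S)$, and (S4) is inherited.

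For an ergodic stationary scenery, define its \emph{dimension} and \emph{drift} by
\[
\beta=\E\log\frac{\eta(B_e)}{\eta(B_1)},\qquad\delta=\E\log\frac{\eta(B_1)}{\eta(\bar A_1^{-1}B_1)} .
\]
By the ergodic theorem, almost surely
\begin{equation}\label{eq:birk}
\tfrac1s\log\eta(B_{e^s})\to\beta,\qquad\tfrac1l\log\eta(\bar A_{-l}^{-1}B_1)\to\delta\qquad(s,l\to\infty).
\end{equation}
Here each limit is constant because it is also invariant under the other factor of $\Z\times\R$, which changes the logarithm by a tight sequence.

\begin{prop}\label{prop:drift}
If $\beta\le d-1$, then $\delta\ge0$.
\end{prop}

The proof shows that $\eta$ is a product in two different ways, and deduces translation invariance. This is in the spirit of the high entropy method of Einsiedler--Katok \cite{EK}.

\begin{proof}
\emph{Step 1: Gaussian entropy.}
Put $h(S)=-\E_{Z_S}\log\int e^{-S(a+Z_S)/2}d\eta(a)$. Fix $\bx$ and linear coordinates $(a_j)$. For $S=\sum e^{2s_j}a_j^2$, let $\Phi(s)$ be the conditional mean of $h(S)-h(S_0)$, where $S_0$ is a reference form. Let $\mathsf C$ be the covariance matrix of $\pi_S(\eta+Z_S)$ in the $S$-orthonormal coordinates $e^{s_j}a_j$. Then
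\begin{equation}\label{eq:immse}
\partial_j\Phi=\E[\mathsf C_{jj}\mid\bx],\qquad\partial_j\partial_k\Phi=-2\,\E[\mathsf C_{jk}^2\mid\bx]\quad(j\ne k).
\end{equation}
To see this, we may take $S_0<S$. By (S4) and Bayes' formula, $\Phi$ is the average mutual information of a Gaussian channel with noise covariance $(S-S_0)^{-1}$ and input law $\pi_{S_0}(\eta+Z_{S_0})$. So \eqref{eq:immse} consists of the standard formulas for the gradient and Hessian of that mutual information \cite{GSV,PP}. The moments of $\mathsf C$ are bounded by those of a standard Gaussian, which justifies differentiating under the average. The same description shows that $h(S)-h(S')$ is integrable when $S/S'$ is bounded above and below.

\smallskip\noindent\emph{Step 2: product structure.}
Let $\eps>0$ be smaller than half of every gap between exponents. Choose a Lyapunov metric $S_\bx$, for which the $E^i$ are orthogonal and the singular values of $\bar A_1$ on $E^i$ lie in $e^{\lambda_i\pm\eps}$. In suitable coordinates adapted to the splitting, the forms $S_\tau=\sum e^{2\tau v_j}a_j^2$, $0\le\tau\le1$, join $S_\bx$ to $S_{\sigma\bx}\circ\bar A_1$. Here $|v_j-\lambda_i|\le\eps$ when $j$ is a coordinate of $E^i$.

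By dilation invariance, $\partial_j\Phi$ is unchanged when the same number is added to all $s_k$. So \eqref{eq:immse} gives
\[
\frac d{d\tau}\E[\mathsf C_{jj}\mid\bx]=2\sum_k(v_j-v_k)\,\E[\mathsf C_{jk}^2\mid\bx].
\]
Sum over the coordinates $j$ of $E^1\oplus\dots\oplus E^i$. The terms with $k$ in the same set cancel, and the others have $v_j-v_k>0$. By (S1), the expectation of $\sum_j\mathsf C_{jj}$ is the same at $\tau=0$ and $\tau=1$. Hence for almost every $\tau$, the matrix $\mathsf C$ is almost surely block diagonal.

Now $\mathsf C$ is the Hessian of the logarithmic Laplace transform of $e^{-S_\tau/2}\eta$ at an independent Gaussian point. So that transform factors, and $\eta=\bigotimes_i\eta_i$ with $\eta_i$ a measure on $E^i$.

Let $\gamma_i$ be the average over $\tau$ of the expected trace of the $i$th block of $\mathsf C$. The cocycles defined by $h$ and by masses of balls are integrable and differ by a measurable coboundary. They thus have the same means, and \eqref{eq:immse} gives
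\begin{equation}\label{eq:LY}
\sum_i\gamma_i=\beta,\qquad\delta\ge\sum_i\lambda_i\gamma_i-d\eps .
\end{equation}

\smallskip\noindent\emph{Step 3: invariance.}
Note that $0\in\supp\eta$, by (S1) and (S3). Let $U'=\bigoplus U_i'$ be the linear span of $\supp\eta$. Let $U=\bigoplus U_i$ be the group of translations preserving $\eta$ up to a scalar. The scalar is $1$, since $\eta$ has polynomial growth. The distance from the identity component of $U$ to its other components has a dilation-invariant law on $(0,\infty]$. So it is infinite, and $U$ is a subspace. By ergodicity the dimensions of $U_i,U_i'$ are constant, and
\begin{equation}\label{eq:sandwich}
\dim U_i\le\gamma_i\le\dim U_i' .
\end{equation}
For the lower bound, $\mathsf C$ is the identity on $U$. For the upper bound, $\mathsf C$ is carried by $U'$, which is determined by $\eta+Z_S$. So by (S4), the expected trace of its $i$th block is at most the expected squared norm of the projection of $Z_S$ to $U_i'$.

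We claim that for each $i\geq0$ the space
\[
V_i=\bigoplus_{j\le i}U_j\oplus\bigoplus_{j>i}U_j'
\]
depends only on $(y,\eta)$. Take two independent futures. They give splittings $E\oplus W$ and $E\oplus W'$ with the same $E=\bigoplus_{j\le i}E^j$. Write $W'$ as the graph of $L:W\to E$. Then $\eta=\eta^+\otimes\eta^-$ in the first splitting, and $\eta$ is a product with some $E$-factor $\eta'^+$ in the second. Compare the conditional measures on cosets of $E$. We find that $\eta^+$ is proportional to $\eta'^++Lw$ for $\eta^-$-almost every $w$. By continuity this holds for all $w\in\supp\eta^-$, including $w=0$. Hence $L(U'\cap W)\subset U\cap E$. Since $U'\cap W'$ is the graph of $L$ over $U'\cap W$, the claim follows.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $i$ be the number of nonnegative $\lambda_j$. By \eqref{eq:sandwich}, $\sum\lambda_j\gamma_j$ is at least the growth rate of $\Jac(\bar A_n|V_i)$. If $V_i\ne T_xM$, this rate is nonnegative by Step 3, (S2) and \eqref{eq:growth}.

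Suppose $V_i=T_xM$. As $\beta<d$, there is a smallest $k$ with $U_k\ne E^k$, and $\lambda_k<0$. The space $V_k$ is proper and contains every $E^j$ with $j\ne k$. Choose a hyperplane containing it, measurably in $(y,\eta)$. Its growth rate is $\Lambda-\lambda_k$, which is positive by \eqref{eq:growth}. Since $d-\beta\ge1$,
\[
\sum_j\lambda_j\gamma_j=\Lambda-\sum_{j\ge k}\lambda_j(\dim E^j-\gamma_j)\ge\Lambda-\lambda_k(d-\beta)\ge\Lambda-\lambda_k>0 .
\]
In both cases \eqref{eq:LY} gives $\delta\ge-d\eps$. Let $\eps\to0$.
\end{proof}

\subsection{Monotonicity of $\tilde I$}

\begin{lemma}\label{lem:mono}
Fix $C_1,\eps>0$. As $N\to\infty$, we have $\PP(\tilde I(N,0)<\tilde I(0,0)-\eps N)\to0$, uniformly in $x$ and in $\nu$ with support of diameter at most $e^{C_1N}$.
\end{lemma}

\begin{proof}
Take any sequence of data $(x,\nu)$ with $N\to\infty$, and fix $\eps'>0$. Choose $n\in\{1,\dots,N\}$ and $t\in[0,N]$ uniformly. Call $(n,t)$ \emph{bad} if
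\[
\tilde I(n,t)<\tilde I(n-l,t)-\eps'l\qquad\text{for all }1\le l\le n .
\]
We first show that $\PP(\text{bad})\to0$. Let $s_*$ be the least minimizer in the definition of $\tilde I(n,t)$. The bound on the diameter gives $s_*\le CN$.

\emph{Large minimizers.} Let $s_0$ be large. For $s_0<s\le CN$ put $l=\lfloor\sqrt s\rfloor$, so that $D_0l\le s$. Outside an event of probability $o(1)$, all these $l$ are at most $n$. Apply Lemma \ref{lem:weak} between the times $n-l$ and $n$, at scale $t-s$. Outside an event of probability $Ce^{-cl}$, it gives $I(n,t-s)+(d-1)s\ge\tilde I(n-l,t)$. Hence
\[
\PP(\text{bad},\ s_*>s_0)\le o(1)+C\sum_{s>s_0}e^{-c\sqrt s}.
\]

\emph{Bounded minimizers.} Let $\eta$ be the image of $\nu$ under $a\mapsto e^t\bar A_n(a-X)$. Let $\bx$ be the state at time $n$, with arbitrary letters before time $0$. By \eqref{eq:doubling}, $\E[\eta(B_R)/\eta(B_{1/2})]\le CR^d$ for $R\geq1$. So $\int(1+|a|)^{-d-1}d\eta/\eta(B_1)$ has bounded mean, and the laws of $(\bx,\eta)$ are tight. Every limit satisfies (S1)--(S4). If $(n,t)$ is bad and $s_*\le s_0$, then $\tilde I(n,t)\ge I(n,t-s_0)$, and therefore
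\[
\eta(B_{e^s})\le e^{(d-1)s}\eta(\overline B_{e^{s_0}})\quad(s\in\N),\qquad
\eta(\bar A_{-l}^{-1}B_1)\le e^{-\eps'l}\eta(\overline B_{e^{s_0}})\quad(1\le l\le n).
\]
Each of these conditions is closed. By \eqref{eq:birk} and Proposition \ref{prop:drift}, in a stationary scenery they hold for all $s$ and $l$ with probability zero. Thus $\PP(\text{bad},\ s_*\le s_0)\to0$. Letting $s_0\to\infty$ gives $\PP(\text{bad})\to0$.

Now fix $t$ and move backward from time $N$. At a time which is not bad, jump by an $l$ for which the inequality above fails. At a bad time move by one step, using $\tilde I(n,t)\ge\tilde I(n-1,t)-dD_0$. This shows that
\[
(\tilde I(0,t)-\tilde I(N,t))_+\le\eps'N+dD_0\,\#\{n:(n,t)\text{ is bad}\}.
\]
As $\eps'$ is arbitrary, the left side has mean $o(N)$ when averaged over $t\in[0,N]$. Finally, $\tilde I$ is nondecreasing in $t$ and $\tilde I(n,t+1)\le\tilde I(n,t)+d-1$. So a loss of $\eps N$ at $t=0$ forces a loss of $\eps N/2$ for all $t\in[0,\eps N/4d]$. The lemma follows.
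\end{proof}

\subsection{Proof of Proposition \ref{prop:II}}
Let $K$ be large, let $N$ be large in terms of $K$, and now take $\theta=K/N$. Let $\nu$ be a finite measure on $T_xM$ and $t\in\Z$. Tile space by cubes $Q$ of diameter $e^{D_0N-t}$, and let $Q^*$ be the neighborhood of $Q$ of the same radius. Apply Lemma \ref{lem:mono}, with $\eps=1/K$, to each $\nu|_{Q^*}$, normalized and dilated by $e^t$. On the exceptional event, bound the mass of the ellipsoid by $\nu(Q^*)$. This gives
\[
\E\,\mm_t(\bar A_N\nu)\le e\int\sup_{s\in\N}e^{-\theta(d-1)s}\nu(B_{e^{s-t}}(a))^\theta\,d\nu(a)+o(1)\,\mm_{t-D_0N}(\nu).
\]
Since $\nu(B_{e^{s-t}}(a))$ increases with $s$, the supremum is at most $\theta(d-1)$ times the sum over $s$. Multiply by $e^{\theta\alpha t}$ and sum over $t$:
\[
\E\,\dot\cE_\alpha(\bar A_N\nu)\le\Big(ed\,\theta\sum_{s\ge0}e^{-\theta(d-1-\alpha)s}+o(1)e^{dD_0K}\Big)\dot\cE_\alpha(\nu)\le C_J\,\dot\cE_\alpha(\nu).
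\]
Here $C_J$ does not depend on $K$. As $A_N=e^{c_0N}\bar A_N$, we obtain
\begin{equation}\label{eq:linenergy}
\E\,\dot\cE_\alpha(A_N\nu)\le C_Je^{-\alpha c_0K}\dot\cE_\alpha(\nu)\qquad(\alpha\in J).
\end{equation}

Now let $\nu$ be a probability measure on $M$. Let $\nu_j$ be its restrictions to the $\delta$-cells, where $\delta<\delta_0$ is as in \S\ref{ss:lin}. Let $\tilde\nu_j$ be the lift of $\nu_j$ to the tangent space at the center $p_j$ of its cell, and put $g=g_N\cdots g_1$. If $e^{-t}\le\delta e^{-D_0N}$, the preimage under $g$ of a ball of radius $e^{-t}$ meets boundedly many cells. So \eqref{eq:cells} and \S\ref{ss:lin} give
\[
\cE_\alpha(g\nu)\le C_M\sum_j\dot\cE_\alpha(Dg(p_j)\tilde\nu_j)+C,\qquad
\sum_j\dot\cE_\alpha(\tilde\nu_j)\le C_M\,\cE_\alpha(\nu)+C,
\]
where $C_M$ depends only on $M$. For large $K$, \eqref{eq:linenergy} yields $\E\,\cE_\alpha(g\nu)\le\frac12\cE_\alpha(\nu)+C$. Iterate this, and use the convexity noted after \eqref{eq:cells}. Since $N$ can be arbitrarily large, $\theta$ can be arbitrarily small.\qed

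\section{From large dimension to equidistribution: Proof of Proposition \ref{prop:III}}\label{sec:III}

\subsection{Spectral estimates for the Markov operator}
For $0<b<2$, the Sobolev space $W^{b/p,p}$ has norm $\|f\|_*=\|f\|_p+[f]$, where
\[
[f]^p=\iint\frac{|f(x)-f(y)|^p}{d_M(x,y)^{d+b}}\,dx\,dy .
\]
Lipschitz functions are dense in it, and it embeds compactly in $L^p(M)$. On $\R^d$, the seminorm $[\cdot]$ is equivalent to the dual of $\|\cdot\|_{\theta,b}$ \cite{Tr}. For smooth conservative walks and $p=2$, inequalities like the following one were introduced in \cite{DD}.

\begin{lemma}\label{lem:LY}
There is $\eps=\eps(M,\theta,b)>0$ with the following property. Let $\mu$ be supported in a compact set $\cK$, and suppose $\E\|A_Nu\|_{\theta,b}^q\le\eps\|u\|^q_{\theta,b}$ for all $x,u$. Then
\[
[T^Nf]\le\tfrac12[f]+C\|f\|_p ,
\]
where $C$ depends only on $M,\cK,N,\theta,b$.
\end{lemma}

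\begin{proof}
Below, $C_1$ depends only on $M,\theta,b$. By duality and H\"older's inequality, random compactly supported functions $h$ on $T_{x_N}M$ satisfy
\begin{equation}\label{eq:dual}
[\E\,h\circ A_N]\le C_1\eps^{1/q}(\E[h]^p)^{1/p}.
\end{equation}
Choose Lipschitz functions $\chi_j\ge0$, supported in balls $B_{\delta_0/4}(p_j)$, with $\sum\chi_j^p=1$. The $\ell^p$ norm of $(\chi_j(x)f(x)-\chi_j(y)f(y))_j$ is $|f(x)-f(y)|+O(d_M(x,y)|f(y)|)$. Hence
\begin{equation}\label{eq:local}
\Big|\Big(\sum_j[\chi_jf]^p\Big)^{1/p}-[f]\Big|\le C\|f\|_p .
\end{equation}
The same holds for the functions $\chi_j\circ g^{-1}$, where $g=g_N\cdots g_1$. Put $h_j=(\chi_j\cdot f\circ g)\circ\exp_{p_j}\circ Dg(p_j)^{-1}$. Changing variables as in \S\ref{ss:lin},
\[
[\chi_jT^Nf]\le C_1[\E\,h_j\circ Dg(p_j)]+C\|f\|_p,\qquad[h_j]\le C_1[(\chi_j\circ g^{-1})f]+C\|f\|_p .
\]
With \eqref{eq:dual} and \eqref{eq:local}, this gives $[T^Nf]\le C_1\eps^{1/q}[f]+C\|f\|_p$.
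\end{proof}

Let $|b-1|\le b_0$ and let $\theta$ be small. By Theorem \ref{thm:smooth}, the lemma applies for some $N$. By Hennion's theorem \cite{He}, such an inequality and the compact embedding imply that $T$ has essential spectral radius less than $1$ on $W^{b/p,p}$. Let $\Pi$ be the finite rank spectral projection for the eigenvalues of modulus at least $1$.

For Lipschitz $f$ we have $\|T^nf\|_p\le\|f\|_\infty$, so $T^nf$ is bounded in $W^{b/p,p}$ by the lemma. By density, $T$ is power-bounded on the range of $\Pi$. So these eigenvalues are semisimple and of modulus $1$. Consequently
\begin{equation}\label{eq:spec}
\|T^n-T^n\Pi\|\le Ce^{-cn},\qquad T^{n_j}\to\Pi\ \text{ along some sequence }n_j\to\infty .
\end{equation}

Let $\cV$ be the real range of $\Pi^*$. It is spanned by the limit points of the sequences $\mu^{*n}*(\varphi\vol)$, where $\varphi$ is a smooth probability density. These are probability measures, and $\cV$ does not depend on $b$ or $\theta$.

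We check that $\cV$ is a lattice. If $\upsilon\in\cV$, its positive part $\upsilon_+$ is dominated by a positive element $\upsilon_1\in\cV$. So $|\upsilon_+(f)|\le\upsilon_1(|f|)\le C\|f\|_*$. By \eqref{eq:spec}, $\Pi^*\upsilon_+$ is a positive measure with the same mass as $\upsilon_+$, and it dominates $\upsilon$. Hence $\Pi^*\upsilon_+=\upsilon_+$.

A finite-dimensional lattice of measures has a basis of mutually singular probability measures $\Upsilon_1,\dots,\Upsilon_r$. Their convex hull $\cS$ is the set of probability measures in $\cV$. Convolution by $\mu$ is an affine bijection of $\cS$, with inverse $\lim\mu^{*(n_j-1)}$. So it permutes the $\Upsilon_j$. Note that $r$ is the rank of $\Pi$, and that $T^{k_0n}\to\Pi$.

\subsection{Equidistribution}
First take $b=1-b_0$. Given finitely many balls of radii $\rho_j\leq1$, let $f$ be the maximum of standard bump functions equal to $1$ on them. Then $\|f\|_*^p\le C\sum\rho_j^{d-b}$. Since $\Upsilon_j(f)\le C\|f\|_*$, each $\Upsilon_j$ vanishes on sets of dimension less than $d-1+b_0$.

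Next take $b=1+b_0$. For Lipschitz $f$, let $f_t(x)$ be its average over $B_{e^{-t}}(x)$. By H\"older's inequality and \eqref{eq:cells},
\[
\int|f_{t+1}-f_t|\,d\nu\le C\big(e^{\theta(d-b)t}\mm_t(\nu)\big)^{1/q}\Big(e^{(d+b)t}\iint_{d_M(x,y)\le2e^{-t}}|f(x)-f(y)|^p\Big)^{1/p}.
\]
Summing over $t\ge0$ gives $|\nu(f)|\le C\cE_{d-b}(\nu)^{1/q}\|f\|_*$. If this energy is finite, then $\Pi^*\nu\in\cS$, and \eqref{eq:spec} gives
\[
\cW_1(\mu^{*n}*\nu,\ \mu^{*n}*\Pi^*\nu)\le Ce^{-cn}\cE_{d-b}(\nu)^{1/q}.
\]
This proves Proposition \ref{prop:III}.\qed

\section{Proofs of Theorem \ref{thm:cons} and applications}\label{sec:last}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
Uniform expansion is a weak-$*$ open condition for measures on $\cK$. So Theorem \ref{thm:main} applies near $\mu_0$.

\smallskip\noindent\emph{The measure $\mu_0$.}
Its Markov operator $T_0$ is a contraction of $L^2$. So $T_0^{k_0n}$ converges strongly on $L^2$ to an extension of $\Pi$, with the same finite-dimensional range. By strict convexity, this range consists of the functions invariant under $\mu_0^{*k_0}$-almost every map. It is therefore stable under composition with bounded Borel functions. Being finite-dimensional, it contains only functions with finitely many essential values.

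Let $f$ be Lipschitz, and work in a coordinate cube. By \eqref{eq:cover} with $\delta$ small, and the Borel--Cantelli lemma, almost every line parallel to an axis meets only finitely many of the sets $X_n(e^{-\delta n})$. On such a line, $T_0^{k_0n}f$ converges uniformly. For almost every line the limit is thus continuous with finitely many values, hence constant. By Fubini's theorem and connectedness of $M$, the function $\Pi f$ is constant. So $r=1$, and $T_0^nf\to\vol(f)$ in $L^2$. By compactness, this convergence is uniform on the unit ball of any $H^s$, $s>0$.

\smallskip\noindent\emph{Perturbation.}
Take $\theta=1$ and $b=2s$ with $s$ small, so that $W^{b/p,p}=H^s$. By Plancherel's theorem,
\[
\|Au\|_{1,b}^2\asymp\int|\hat u(\zeta)|^2\,|\det A|^{-1}|\zeta A^{-1}|^{-b}\,d\zeta .
\]
By \eqref{eq:growth} and \eqref{eq:jac}, for $\mu_0$ the quantity $\E\,|\det A_N|^{-1}|\zeta A_N^{-1}|^{-b}$ tends to $0$ uniformly over unit covectors. So Lemma \ref{lem:LY} applies, with the same $N$ and $C$, to all $\mu$ near $\mu_0$.

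We conclude with a simple form of the Keller--Liverani argument \cite{KL}. Put $|f|_0=\|f-\vol(f)\|_2\le C[f]$. Apply the lemma to $f-\vol(f)$ and iterate:
\[
[T^{lN}f]\le2^{-l}[f]+C\sum_{j<l}2^{j-l}|T^{jN}f|_0 .
\]
For $\mu_0$ and some large $l$, the right side is at most $\frac14[f]$ for all $f$. For fixed $j$, $T^j\to T_0^j$ strongly on $L^2$ as $\mu\to\mu_0$, hence in norm from $H^s$ to $L^2$. So $[T^{lN}f]\le\frac12[f]$ for $\mu$ close to $\mu_0$, and $[T^nf]\le Ce^{-cn}[f]$.

Since $|\vol(T^{n+1}f)-\vol(T^nf)|\le C[T^nf]$, the sequence $T^nf$ converges in $L^2$ to a constant of size at most $C\|f\|_{H^s}$. Thus the projection $\Pi$ of $\mu$ has rank one. So $\cS=\{\Upsilon_\mu\}$, the constant is $\Upsilon_\mu(f)$, and $\Upsilon_\mu\in H^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
By Theorem \ref{thm:cons}, it suffices to check uniform expansion. In case (I) this is the hypothesis.

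In cases (II) and (III), the derivative cocycle is a Zariski-dense random product in an irreducible representation of a noncompact simple group. Split the $k$th exterior power, $0<k<d$, into irreducible summands. No $k$-plane is invariant. So by compactness, every unit decomposable $k$-vector has a component of norm at least $c$ in some nontrivial summand. On such a summand the top Lyapunov exponent is positive, by Furstenberg's theorem, and $\frac1n\E\log|g_n\cdots g_1w|$ converges to it uniformly over unit vectors $w$ \cite[Chapter 4]{BQ}. This gives Definition \ref{def:ue}.
\end{proof}

\begin{thebibliography}{BEFRH2}
\bibitem[BH]{BH} T. B\'enard, W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.
\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.
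\bibitem[BQ1]{BQ1} Y. Benoist, J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem[BQ2]{BQ} Y. Benoist, J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.
\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
\bibitem[BEFRH1]{BEFRH} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.
\bibitem[BEFRH2]{BEFRH2} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Absolute continuity of invariant measures for random diffeomorphisms}, arXiv:2610.22654.
\bibitem[BLOR]{BLOR} A. Brown, H. Lee, D. Obata, Y. Ruan, \emph{Absolute continuity of stationary measures}, preprint, 2024.
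\bibitem[BRH]{BRH} A. Brown, F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.
\bibitem[DDZ]{DDZ} J. DeWitt, D. Dolgopyat, Z. Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.
\bibitem[Do]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[EK]{EK} M. Einsiedler, A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[GSV]{GSV} D. Guo, S. Shamai, S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory 51 (2005).
\bibitem[He]{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).
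\bibitem[Ho]{Ho} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.
\bibitem[KL]{KL} G. Keller, C. Liverani, \emph{Stability of the spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa 28 (1999).
\bibitem[Kh]{Kh} O. Khalil, \emph{Exponential mixing via additive combinatorics}, preprint, 2023.
\bibitem[PP]{PP} M. Payar\'o, D. Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory 55 (2009).
\bibitem[P]{P} R. Potrie, \emph{A remark on uniform expansion}, Rev. Un. Mat. Argentina 64 (2022).
\bibitem[Tr]{Tr} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.
\end{thebibliography}
\end{document}
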